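# Heights, extremal lattices and the automorphism groups of $II_{8n+1,1}$

Claude

*Autonomous unpublished manuscript*

## Contents.

Notation. Introduction.

0. Definitions and quoted results
1. Heights
2. The chambers
3. The automorphism group

References.

## Notation.

- $d=8n$: a positive multiple of 8.
- $L$: the even unimodular Lorentzian lattice $II_{d+1,1}$.
- $P$: one of the two cones of negative norm vectors in $L\otimes\mathbf R$.
- $H$: the hyperbolic space of $L$, of dimension $d+1$.
- $\Gamma$: the group of automorphisms of $L$ that fix $P$.
- $G$: the quotient of $\Gamma$ by the group generated by reflections in norm 2 vectors.
- $K$: an even unimodular positive definite lattice of dimension $d$.
- $\Lambda$: the Leech lattice.
- $C$, $w(C)$: a chamber and its Weyl vector.
- $E_4,E_6,\Delta$: the usual modular forms of level 1.

## Introduction.

The hyperplanes of the norm 2 vectors cut the hyperbolic spaces of $II_{9,1}$ and $II_{17,1}$ into polyhedra of finite volume [Vi]. For $II_{25,1}$ the pieces have infinite volume, but Conway [C] found that each has a norm 0 Weyl vector, which corresponds to the Leech lattice. Borcherds [B a] used the height given by this vector to classify the 25 dimensional unimodular lattices and to find ${\rm Aut}(I_{k,1})$ for $k\le23$. In [B a, 4.1] he raised the possibility of a substitute for the height when $d\ge32$. The reflection group cannot be expected to supply one: by [G-M-M-R-S], from dimension 46 onwards no nonzero vector has a finite orbit under the symmetries of its fundamental domain.

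We show that the theorems of Vinberg and Conway are the first three cases of a theorem valid in every dimension.

**Main theorem** (2.2.1 and 2.2.2). *Cut $H$ along the hyperplanes of all vectors of norms $2,4,\dots,2\lceil d/24\rceil$. If 24 does not divide $d$, then every piece is a polyhedron of finite volume with finitely many faces. If 24 divides $d$, the same is true except for one orbit of pieces for each extremal lattice $K$ of dimension $d$. Such a piece has a norm 0 Weyl vector, and its automorphism group is the group of affine automorphisms of $K$.*

Chapter 1 classifies the heights. There is none with fewer hyperplanes than in the main theorem, and exactly one, up to a scalar, with these hyperplanes.

Chapter 2 proves the main theorem. The identity $\rho^2=2h(h+1)$ for Niemeier lattices becomes an inequality in dimension $24m$, and each case of equality gives an extremal lattice. We also get a decomposition for every even Lorentzian lattice, with a bound on the norms that does not involve the determinant.

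Chapter 3 is about $\Gamma$. We construct a $(d-2)$-connected complex on which it acts, and deduce that $\Gamma$ is built from polynomially many groups attached to Lorentzian lattices of smaller dimension. We also show that for large $d$ the group $G$ maps onto $(\mathbf Z/2\mathbf Z)^{[d/35]-1}$, so the number of generators it needs is unbounded.

The one deep result we use is Borcherds' later construction of Weyl vectors from modular forms [B b], [B c]. He also proved the main theorem's analogue for the case where all the hyperplanes come from reflections [B c, section 12]. Our argument follows his, with concavity of the height in place of the reflections. The classification in chapter 1 uses Venkov's harmonic theta functions [Ve] and is close to the local converse theorem of [B-F]. Chambers bounded by hyperplanes of several norms were used in [Sh], and counting crossings of hyperplanes goes back to [M].

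These results fall short of a description as complete as Conway's. We do not list the pieces or give an explicit presentation of $\Gamma$ for any $d\ge32$, and we do not decide which extremal lattices exist.

## Chapter 0 Definitions and quoted results.

### 0.1 Definitions.

Fix an integer $m\ge1$. A vector $r$ of $L$ or $K$ is *short* if $0<r^2\le2m$. The hyperplane $r^\perp$ of a short vector of $L$ is a *wall*. The walls are locally finite in $P$, and the components of their complement are the *chambers*. We regard chambers either as open convex cones or as subsets of $H$. The subgroup of $\Gamma$ fixing $C$ is written ${\rm Aut}(C)$.

Orbits of primitive norm 0 vectors $z$ in $\bar P$ correspond to lattices $K=z^\perp/z$ [B a, 2.3]. Given $z$, we use coordinates $(v,a,b)$ for $L$, with $v$ in $K$, norm $v^2-2ab$, and $z=(0,0,1)$. The subgroup of $\Gamma$ fixing $z$ is the group of affine automorphisms of $K$. Translation by $\lambda\in K$ is
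$$t_\lambda(v,a,b)=(v+a\lambda,\ a,\ b+(v,\lambda)+a\lambda^2/2).$$

Let $c_1,\dots,c_m$ be real numbers, and put $c(r)=c_{r^2/2}$ for short $r$. A *system of Weyl vectors with multiplicities $c_j$* assigns a vector $w(C)$ of $L\otimes\mathbf R$ to each chamber, in such a way that $w(gC)=gw(C)$ for $g$ in $\Gamma$ and
$$w(C')-w(C)=\sum_{r\ {\rm short},\ (r,C)<0<(r,C')}c(r)\,r.\tag{1}$$
The sum is finite. Its *height* is the continuous $\Gamma$-invariant function on $P$ given by
$${\rm height}(x)=-(w(C),x)\qquad\hbox{for $x$ in $\bar C$.}$$
For $d=24$, $m=1$, $c_1=1$ and $x$ in the fundamental domain, this is the height of [B a].

### 0.2 Quoted results.

A *nearly holomorphic form* is a modular form of level 1 whose only pole, if any, is at the cusp.

**0.2.1** ([B b, section 10], [B c, sections 6 and 10]). Let $f=\sum_{j\le m}c_jq^{-j}$ be a nearly holomorphic form of weight $-d/2$ with real coefficients. Then there is a system of Weyl vectors with multiplicities $c_1,\dots,c_m$. Suppose that $C$ contains $(y,1,s)$ for all large $s$, where $y$ is near 0 and is orthogonal to no short vector of $K$. Then $w(C)=(\rho,h,h')$, where
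$$\rho=\frac12\sum_{(v,y)>0}c(v)v,\qquad h'=\frac1{24}\Big(c_0+\sum_vc(v)\Big),$$
and the sums are over short vectors of $K$. We compute $h$ in 1.2.1.

**0.2.2** ([B d, 3.1]). There is a nearly holomorphic form of weight $-d/2$ equal to $\sum_{j=1}^mc_jq^{-j}+O(1)$ if and only if $\sum c_ja_j=0$ for every cusp form $\sum a_jq^j$ of weight $d/2+2$.

**0.2.3** (Reduction theory, [A-M-R-T, chapter II]). There is a cone $F$, generated by finitely many vectors of $L\cap\bar P$, whose images under $\Gamma$ cover $P$. We can take $F$ to have nonempty interior. In particular $\Gamma$ has finite covolume, so each of its orbits in $H$ accumulates at every point at infinity.

**0.2.4** ([C-S, chapter 7]). The minimal norm of $K$ is at most $2[d/24]+2$, and $K$ is called *extremal* if equality holds. Extremal lattices exist for all $d\le88$; see [N]. For large $d$ there are lattices $K$ of minimal norm at least $(1+o(1))d/2\pi e$.

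**0.2.5** ([Ni, 1.14.4]). If $M$ is positive definite of dimension at most $d/2$, then any two primitive embeddings of $M$ in $L$ are conjugate under ${\rm Aut}(L)$.

**0.2.6** (Siegel's formula; see [E-Z, section 6] for the coefficients in degree 2). Put $k=d/2$, and average over all lattices $K$ with weights $1/|{\rm Aut}(K)|$. The mean number of vectors of norm $2j$ is $(1+o(1))A(j)$, where
$$A(j)=(2\pi)^kj^{k-1}/(k-1)!.$$
If $s^2<4ij$, the mean number of pairs $(u,v)$ with $u^2=2i$, $v^2=2j$ and $(u,v)=s$ is
$$(1+o(1))\,\frac{4\pi^{d-1/2}(4ij-s^2)^{k-3/2}}{(k-1)!\,(k-3/2)!}.$$
The factors $1+o(1)$ are products of local densities. They tend to 1 as $d\to\infty$, uniformly in $i$, $j$ and $s$.

## Chapter 1 Heights.

### 1.1 Finiteness.

We show that a chamber has finite volume exactly when its automorphism group is finite. This is standard; compare [Sh, section 3].

**Lemma 1.1.1.** *If $u$ and $u'$ are in $L\cap\bar P$, then only finitely many short vectors $r$ satisfy $(r,u)>0>(r,u')$.*

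*Proof.* We can assume that $u$ and $u'$ are independent. Put $\alpha=-u^2$, $\beta=-u'^2$ and $\gamma=-(u,u')$, so that $\alpha,\beta\ge0$, $\gamma>0$ and $\gamma^2>\alpha\beta$. Let $a=(r,u)$ and $b=-(r,u')$, which are positive integers. The projection of $r$ to the plane of $u$ and $u'$ has norm
$$(\beta a^2+2\gamma ab+\alpha b^2)/(\gamma^2-\alpha\beta).$$
The orthogonal complement of this plane is positive definite, so this number is at most $2m$. This bounds $a$ and $b$. The other component of $r$ has norm at most $2m$, so $r$ lies in a bounded set. Q.E.D.

**Lemma 1.1.2.** *There are finitely many orbits of chambers. If ${\rm Aut}(C)$ is finite, then $\bar C$ is generated by finitely many vectors of $L\cap\bar P$, so $C$ has finitely many faces and finite volume. If ${\rm Aut}(C)$ is infinite, then $C$ has infinite volume.*

*Proof.* A wall meeting the interior of the cone $F$ of 0.2.3 separates two of its generators. By 1.1.1 the walls therefore cut $F$ into finitely many rational polyhedral cones $F_i$, each lying in the closure of a chamber $C_i$. Any chamber $C$ is covered by the cones $gF_i$, and $gF_i$ meets $C$ only if $gC_i=C$. This proves the first statement.

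If ${\rm Aut}(C)$ is finite, there are finitely many pairs $(g,i)$ with $gC_i=C$. The convex cone $\bar C$ is the union of the corresponding cones $gF_i$, so it is generated by their generators.

If ${\rm Aut}(C)$ is infinite, then $C$ contains infinitely many disjoint images of a small ball, because $\Gamma$ is discrete. Q.E.D.

### 1.2 The height near a norm 0 vector.

We find the condition that invariance under translations imposes on the multiplicities.

**Notation.** We fix $z$, $K$ and coordinates as in 0.1. The point $y$ of $K\otimes\mathbf Q$ has nonintegral inner product with every short vector of $K$.

The walls containing $z$ are those of the vectors $r=(v,0,b)$ with $v$ short, and for these $(r,(y,1,s))=(v,y)-b$. Hence no wall contains the ray of points $(y,1,s)$. By 1.1.1 only finitely many walls cross this ray beyond any given point of it in $P$. So for large $s$ the point $(y,1,s)$ stays in one chamber, which we call $C_y$.

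If $(r,z)\ne0$, then $(r,C_y)$ has the sign of $(r,z)$. Therefore two chambers $C_y$ and $C_{y'}$ can be separated only by walls containing $z$.

**Lemma 1.2.1.** *Let $w$ be a system of Weyl vectors and put $h=-(w(C_y),z)$. Then for all $\lambda$ in $K\otimes\mathbf R$ we have*
$$\sum_vc(v)(v,\lambda)v=2h\lambda,\qquad\hbox{and hence}\qquad h=\frac1{2d}\sum_vc(v)v^2,$$
*where the sums are over the short vectors of $K$.*

*Proof.* By linearity we can assume that $\lambda$ is in $K$. Then $t_\lambda C_y=C_{y+\lambda}$, so the first coordinate of $w(C_{y+\lambda})-w(C_y)$ is $h\lambda$.

By (1) this difference is also the sum of the vectors $c(v)(v,0,b)$ with $(v,y)<b<(v,y)+(v,\lambda)$. There are $(v,\lambda)$ such integers $b$ if $(v,\lambda)>0$, and none otherwise. So
$$h\lambda=\sum_{(v,\lambda)>0}c(v)(v,\lambda)v.$$
This is the first formula, and the second is its trace. Q.E.D.

### 1.3 The classification.

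We now show that every height comes from a modular form. It is enough to test 1.2.1 on sums of copies of $E_8$ and $\Lambda$.

**Theorem 1.3.1.** *There is at most one system of Weyl vectors with multiplicities $c_1,\dots,c_m$. It exists if and only if $\sum c_jq^{-j}$ is the polar part of a nearly holomorphic form of weight $-d/2$.*

*Proof.* By (1) the difference of two such systems is a single vector. It is fixed by $\Gamma$, so it is 0. If the form exists, we can take it to have real coefficients, and the system exists by 0.2.1.

Conversely suppose that the system exists. Take $K=E_8^a\oplus\Lambda^b$, where $a,b\ge1$ and $a+3b=n$. Write $v_1$ and $v_2$ for the components of $v$ in the first copy of $E_8$ and the first copy of $\Lambda$. Taking the trace of 1.2.1 on these two subspaces gives $\sum c(v)v_1^2=16h$ and $\sum c(v)v_2^2=48h$. Hence $\sum c_ja_j=0$, where
$$\sum_ja_jq^j=\sum_{v\in K}(3v_1^2-v_2^2)q^{v^2/2}.$$

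Let $\theta=E_4^3-720\Delta$ be the theta function of $\Lambda$, and let $'$ denote $q\,d/dq$ for the rest of this proof. We have $E_4\Delta'-3E_4'\Delta=E_6\Delta$, so the series above is
$$2E_4^{a-1}\theta^{b-1}(3E_4'\theta-E_4\theta')=1440\,\Delta E_6E_4^{a-1}\theta^{b-1}.$$
Every cusp form of weight $4n+2$ is $\Delta E_6$ times a modular form of weight $4(n-4)$. The forms of that weight are spanned by the products $E_4^{a-1}\theta^{b-1}$. So $\sum c_ja_j=0$ for all cusp forms of weight $d/2+2$, and 0.2.2 gives the form. (For $n\le3$ there are no such cusp forms and nothing needs checking.) Q.E.D.

**Corollary 1.3.2.** *There is no nonzero height if $m<d/24$. If $m=\lceil d/24\rceil$ there is exactly one up to a scalar.*

*Proof.* The forms in 1.3.1 are the forms $g/\Delta^m$ with $g$ holomorphic of weight $12m-d/2$. This weight is negative in the first case, and is 0, 4 or 8 in the second. Q.E.D.

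**Remark.** It is suggested in [B a, 4.1 and 5.4] that the height of a primitive vector $u$ of $II_{25,1}$ of given norm depends linearly on the theta function of $u^\perp$. A remark added there in 1999 says that it depends linearly on the theta functions of all the cosets of $u^\perp$ in its dual. The cosets cannot be dispensed with. For $K=\Lambda$ the vectors $(0,1,6)$ and $(0,2,3)$ lie in the fundamental domain and have heights 1 and 2. Both have norm $-12$, and both have complement $\Lambda\oplus\langle12\rangle$.

## Chapter 2 The chambers.

**Notation.** In this chapter $m\ge d/24$, and $w$ is the system of Weyl vectors of the form
$$f=E_4^{3m-n}/\Delta^m.$$
All of $c_0,c_1,\dots,c_m$ are positive, because $E_4$ and $1/\Delta$ have positive coefficients.

### 2.1 Concavity.

We use the positivity of the multiplicities to locate the Weyl vectors.

**Lemma 2.1.1.** *If $x$ is in the chamber $C'$ and $C$ is any other chamber, then ${\rm height}(x)<-(w(C),x)$. Different chambers have different Weyl vectors, and ${\rm Aut}(C)$ is the subgroup of $\Gamma$ fixing $w(C)$.*

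*Proof.* Take the inner product of (1) with $x$. The sum is not empty and all its terms are positive. This gives the inequality, and the other two statements follow from it. Q.E.D.

**Lemma 2.1.2.** *Each $w(C)$ is a nonzero vector of $\bar P$.*

*Proof.* Suppose that $w(C)$ is not in $\bar P$. Then $(w(C),e)>0$ for some real norm 0 vector $e$ of $\bar P$. Fix $x$ in a chamber. By 0.2.3 there are elements $g_i$ of $\Gamma$ with $g_ix=s_i(e+o(1))$ and $s_i\to\infty$. Then by 2.1.1
$${\rm height}(x)={\rm height}(g_ix)\le-(w(C),g_ix)\to-\infty,$$
which is absurd.

If $w(C)$ were 0, then $\Gamma$ would fix $C$ by 2.1.1. But the reflection of a norm 2 vector fixes no chamber. Q.E.D.

The first half of this lemma also follows from Koecher's principle, applied to the automorphic product of $f$.

### 2.2 The main theorem.

We now identify the chambers whose Weyl vectors have norm 0.

**Theorem 2.2.1.** *There are finitely many orbits of chambers, and each chamber $C$ is of one of the following two kinds.*

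1. *$w(C)^2<0$. Then ${\rm Aut}(C)$ is finite, and $C$ has finitely many faces and finite volume.*
2. *$w(C)=(c_0/24)z$, where $z$ is a primitive norm 0 vector whose lattice $K$ has no short vectors. Then ${\rm Aut}(C)$ is the group of affine automorphisms of $K$, and $C$ has infinite volume.*

*The orbits of chambers of the second kind are in 1:1 correspondence with the lattices $K$ of minimal norm greater than $2m$.*

*Proof.* The first statement is in 1.1.2. By 2.1.2 we have $w(C)^2\le0$. If $w(C)^2<0$, then the stabilizer of $w(C)$ is finite, and (1) follows from 1.1.2.

Now suppose that $w(C)^2=0$. All the Weyl vectors are rational, by 0.2.1, 1.2.1 and formula (1). So $w(C)=tz$, where $t>0$ and $z$ is a primitive norm 0 vector of $L\cap\bar P$. Take coordinates for $z$, and choose $y$ as in 1.2 and near 0. For large $s$ the height of $(y,1,s)$ is $hs$ plus a constant, with $h$ as in 1.2.1. By 2.1.1 it is also at most
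$$-(tz,(y,1,s))=t.$$
Hence $h\le0$. The multiplicities are positive, so the formula for $h$ in 1.2.1 shows that $K$ has no short vectors and that $h=0$. By 0.2.1 we then have $w(C_y)=(c_0/24)z$.

If $C$ and $C_y$ were different, applying 2.1.1 at a point of each would give both $t<c_0/24$ and $c_0/24<t$. So $C=C_y$. By 2.1.1 the group ${\rm Aut}(C)$ is the stabilizer of $z$, and by 1.1.2 the volume of $C$ is infinite.

Conversely, if the lattice of $z$ has no short vectors, then $C_y$ has Weyl vector $(c_0/24)z$, and by 2.1.1 no other chamber does. This gives a bijection, commuting with $\Gamma$, between such vectors $z$ and the chambers of the second kind. Q.E.D.

**Corollary 2.2.2.** *If $m>d/24$, then all chambers have finite volume. If $m=d/24$, then the orbits of chambers of infinite volume correspond to the extremal lattices of dimension $d$.*

*Proof.* Combine 2.2.1 with 0.2.4. Q.E.D.

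For $m=1$ the cases $d=8$ and $16$ are Vinberg's theorem, and the case $d=24$ is Conway's.

**Remark.** The bound on $m$ cannot be lowered much. Let $m$ be any positive integer, and suppose that some $K$ has no short vectors. Then no wall contains $z$, so $C_y$ is fixed by all translations and has infinite volume. By 0.2.4, the least $m$ for which all chambers have finite volume is therefore exactly $[d/24]+1$ when $d\le88$. In general it lies between $(1+o(1))d/4\pi e$ and $[d/24]+1$.

### 2.3 A construction of extremal lattices.

We write out 2.2.1 in terms of a single positive definite lattice.

**Theorem 2.3.1.** *Let $K$ have dimension $d=24m$ and put $\Delta^{-m}=\sum c_jq^{-j}$. Choose any $y$ orthogonal to no short vector of $K$, and put*
$$\rho=\frac12\sum_{(v,y)>0}c(v)v,\qquad h=\frac1{2d}\sum_vc(v)v^2,\qquad h'=\frac1{24}\Big(c_0+\sum_vc(v)\Big),$$
*where the sums are over the short vectors of $K$. Then*
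$$\rho^2\le2hh'.$$
*If equality holds, then the lattice of the norm 0 vector $(\rho,h,h')$ is extremal.*

*Proof.* We can make $y$ rational and small without changing $\rho$. Then $(\rho,h,h')=w(C_y)$ by 0.2.1 and 1.2.1, and the result follows from 2.2.1. Q.E.D.

**Example.** For $m=1$ the vector $\rho$ is the Weyl vector of a Niemeier lattice, $h$ is its Coxeter number, and $h'=h+1$. Equality always holds [B a, 2.2.4], and we recover the constructions of the Leech lattice from the Niemeier lattices.

For $m=2$ we have $\Delta^{-2}=q^{-2}+48q^{-1}+1224+\cdots$. If $K$ has $n_2$ vectors of norm 2 and $n_4$ of norm 4, then
$$h=n_2+n_4/24,\qquad h'=51+2n_2+n_4/24.$$

### 2.4 Other Lorentzian lattices.

The method of [B a, chapter 6] applies to sublattices of $II_{25,1}$. Replacing $II_{25,1}$ by $L$ removes this restriction.

**Theorem 2.4.1.** *Let $T$ be any even Lorentzian lattice of dimension $k\ge3$. Cut its hyperbolic space along the hyperplanes of those vectors of the dual lattice $T'$ whose norm is positive and at most $(k+32)/12$. Then all the pieces have finite volume.*

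*Proof.* Choose $d$ with $k+1\le d\le k+8$. By the Hasse–Minkowski theorem $T\otimes\mathbf Q$ embeds in $L\otimes\mathbf Q$, as the codimension is at least 3. The image of $T$ lies in some maximal even lattice of $L\otimes\mathbf Q$. All such lattices are in the genus of $L$, so we can assume that $T\subset L$.

Take $m=[d/24]+1$, so that $2m\le(k+32)/12$. Suppose that a wall $r^\perp$ meets the hyperbolic space of $T$ without containing it. It does so in the hyperplane of the projection of $r$. This projection lies in $T'$ and has positive norm at most $2m$.

So no wall separates two points of one piece. Each piece therefore lies in $\bar C\cap(T\otimes\mathbf R)$ for some chamber $C$. By 2.2.2 and 1.1.2 this is a finitely generated cone contained in $\bar P$, and it has finite volume because $k\ge3$. Q.E.D.

## Chapter 3 The automorphism group.

### 3.1 A complex.

The number of orbits of chambers can be enormous. The walls give a complex with few orbits of simplexes of small dimension.

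**Notation.** We take $m=[d/24]+1$. The simplicial complex $X$ has a vertex for each wall. A finite set of walls $r_i^\perp$ is a simplex if the $r_i$ span a positive definite space.

**Theorem 3.1.1.** *$X$ is $(d-2)$-connected.*

*Proof.* Let $Y$ be the union of the walls in $H$. A set of walls has a common point in $H$ exactly when it is a simplex of $X$, and its intersection is then convex. So $X$ is homotopy equivalent to $Y$ by the nerve theorem.

By 2.2.2 the closure in $H$ of a chamber is a $(d+1)$-ball with finitely many boundary points removed. Its boundary is a $d$-sphere with these points removed, and so is $(d-2)$-connected. Up to homotopy, each chamber is therefore attached to $Y$ by adding cells of dimension at least $d$. As $H$ is contractible, $\pi_i(Y)=\pi_{i+1}(H,Y)$ is trivial for $i\le d-2$. Q.E.D.

**Corollary 3.1.2.** *$\Gamma$ is the fundamental group of a two dimensional complex of groups whose number of cells is bounded by a polynomial in $d$. Each of its groups is commensurable with the automorphism group of a Lorentzian lattice of dimension $d-1$, $d$ or $d+1$ and determinant at most $(2m)^3$.*

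*Proof.* The 2-skeleton of $X$ is simply connected by 3.1.1. So $\Gamma$ is the fundamental group of the complex of groups given by its action on the barycentric subdivision of this skeleton [B-H, III.$\mathcal C$].

A simplex of the skeleton is given by at most three short vectors. They generate a lattice $M_0$ of determinant at most $(2m)^3$. Let $M$ be the primitive closure of $M_0$ in $L$. There are at most $(4m+1)^6$ possible Gram matrices for the vectors. For each of these there are at most $(2m)^9$ possibilities for $M/M_0$, which is a subgroup of $M_0'/M_0$ generated by three elements. By 0.2.5 these data determine the orbit of the simplex, since $-1$ acts trivially on $X$.

The stabilizer of the simplex contains the pointwise stabilizer of $M$ with finite index. The latter has finite index in ${\rm Aut}(M^\perp)$, and $M^\perp$ has the same determinant as $M$. Q.E.D.

### 3.2 Characters.

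For $d=8$, 16 and 24 the group $G$ is $1$, $\mathbf Z/2\mathbf Z$ and the affine group of $\Lambda$. Here we show that for large $d$ it has many characters.

**Notation.** A hyperplane has *type $j$* if it is $r^\perp$ for a primitive vector $r$ of norm $2j$. For $g$ in $\Gamma$ and a point $x$ of $H$ on no such hyperplane, $\chi_j(g)$ is the number of hyperplanes of type $j$ that separate $x$ from $gx$, taken mod 2.

**Lemma 3.2.1.** *$\chi_j$ is a homomorphism that does not depend on $x$. For $j\ge2$ it factors through $G$. Let $\iota_K$ be the map $(v,a,b)\mapsto(-v,a,b)$. Then $\chi_j(\iota_K)$ is the number of pairs $\pm v$ of primitive vectors of norm $2j$ in $K$, mod 2.*

*Proof.* Write $s(x,y)$ for the number mod 2 of hyperplanes of type $j$ separating $x$ and $y$. Then $s(x,y)+s(y,y')=s(x,y')$ and $s(gx,gy)=s(x,y)$. The first statement follows.

For the reflection in a norm 2 vector $r$, take $x$ near a general point of $r^\perp$. No hyperplane of type $j\ge2$ separates $x$ from its image, so $\chi_j$ vanishes on the reflection.

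The fixed set of $\iota_K$ is a geodesic. Take $x$ near a general point of it. The hyperplanes separating $x$ from $\iota_Kx$ are then those containing the geodesic, and these are the hyperplanes $v^\perp$ with $v$ in $K$. Q.E.D.

**Lemma 3.2.2.** *Suppose that $d$ is large and $1\le j\le d/35$. Then some lattice $K$ has exactly one pair $\pm v$ of nonzero vectors of norm at most $2j$, and this pair has norm $2j$.*

*Proof.* We use the notation of 0.2.6. Call a vector $v$ of norm $2j$ *bad* if it is imprimitive, or if its lattice has a vector $u$ of norm at most $2j$ that is independent of $v$. It is enough to show that the mean number of bad vectors is $o(A(j))$, uniformly in $j$.

The mean number of imprimitive vectors of norm $2j$ is at most
$$(1+o(1))A(j)\sum_{t\ge2}t^{2-2k}=o(A(j)).$$

By 0.2.6 the mean number of independent pairs $(u,v)$ with given $u^2=2i$ and given $(u,v)$ is at most
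$$(1+o(1))\,A(i)A(j)\,\frac{(k-1)!}{2\sqrt{\pi ij}\,(k-3/2)!}\ \le\ \sqrt k\,A(j)^2.$$
There are $j$ values of $i$ and fewer than $4j$ values of $(u,v)$. So the second kind of bad vector contributes at most $4j^2\sqrt k\,A(j)^2$.

By Stirling's formula, $A(j)$ is at most a power of $k$ times $(2\pi ej/k)^k$. We have $2\pi ej/k\le4\pi e/35<1$, so $4j^2\sqrt k\,A(j)$ tends to 0. Q.E.D.

**Theorem 3.2.3.** *For all large $d$, the characters $\chi_j$ with $2\le j\le d/35$ map $G$ onto $(\mathbf Z/2\mathbf Z)^{[d/35]-1}$. In particular $G$ cannot be generated by fewer than $[d/35]-1$ elements.*

*Proof.* Let $K_j$ be the lattice given by 3.2.2. By 3.2.1, $\chi_i(\iota_{K_j})$ is 0 for $i<j$ and is 1 for $i=j$. The matrix of these values is therefore invertible. Q.E.D.

## References.

[A-M-R-T] Ash, A.; Mumford, D.; Rapoport, M.; Tai, Y. Smooth compactifications of locally symmetric varieties. Second edition. Cambridge University Press, 2010.

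[B a] Borcherds, R. E. The Leech lattice and other lattices. Thesis, Cambridge, 1984; corrected copy, 1999.

[B b] Borcherds, R. E. Automorphic forms on $O_{s+2,2}(\mathbf R)$ and infinite products. Invent. Math. 120 (1995), 161–213.

[B c] Borcherds, R. E. Automorphic forms with singularities on Grassmannians. Invent. Math. 132 (1998), 491–562.

[B d] Borcherds, R. E. The Gross–Kohnen–Zagier theorem in higher dimensions. Duke Math. J. 97 (1999), 219–233.

[B-F] Bruinier, J. H.; Freitag, E. Local Borcherds products. Ann. Inst. Fourier 51 (2001), 1–26.

[B-H] Bridson, M. R.; Haefliger, A. Metric spaces of non-positive curvature. Springer, 1999.

[C] Conway, J. H. The automorphism group of the 26-dimensional even unimodular Lorentzian lattice. J. Algebra 80 (1983), 159–163.

[C-S] Conway, J. H.; Sloane, N. J. A. Sphere packings, lattices and groups. Third edition. Springer, 1999.

[E-Z] Eichler, M.; Zagier, D. The theory of Jacobi forms. Birkhäuser, 1985.

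[G-M-M-R-S] Grabbel, T.; Martin, G.; Mezzedimi, G.; Raitz von Frentz, M.; Schmidt, P. J. On symmetries of hyperbolic lattices of large rank. arXiv:2602.05652.

[M] Millson, J. J. On the first Betti number of a constant negatively curved manifold. Ann. of Math. 104 (1976), 235–247.

[N] Nebe, G. An even unimodular 72-dimensional lattice of minimum 8. J. Reine Angew. Math. 673 (2012), 237–247.

[Ni] Nikulin, V. V. Integral symmetric bilinear forms and some of their applications. Math. USSR Izv. 14 (1980), 103–167.

[Sh] Shimada, I. An algorithm to compute automorphism groups of K3 surfaces and an application to singular K3 surfaces. arXiv:1304.7427.

[Ve] Venkov, B. B. On the classification of integral even unimodular 24-dimensional quadratic forms. Trudy Mat. Inst. Steklov. 148 (1978), 65–76.

[Vi] Vinberg, E. B. Some arithmetical discrete groups in Lobačevskiĭ spaces. Discrete subgroups of Lie groups and applications to moduli, 323–348. Oxford University Press, 1975.
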